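# Hardness of Reed–Solomon decoding at the Johnson radius

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Guruswami–Sudan algorithm decodes Reed–Solomon codes of rate $R$ up to the Johnson radius $1-\sqrt R$. Deciding whether a nearby codeword exists was known to be hard only at radius $1-R-o(1)$. We close this gap at infinitely many rates in every fixed characteristic. Under the randomized Exponential Time Hypothesis, no $n^{o(\log n)}$-time algorithm distinguishes words within relative distance $1-\sqrt R+o(1)$ of a full-length code from words at distance more than $1-\sqrt R+\Omega(1)$. We also obtain hardness at a constant gap from capacity for every rational rate, and a deterministic reduction from Clique at the Johnson radius for rate $1/4$.

## 1. Introduction

A Reed–Solomon code of length $n$ and dimension $K$ consists of the evaluations of all polynomials of degree less than $K$ at $n$ distinct field elements. Write $\mathrm{RS}(n,K)$ for the full-length code over $\mathbb F_n$. *Bounded distance decoding* asks whether a given word is within Hamming distance $\tau$ of the code. Determining the radius at which this becomes hard is a problem posed by Guruswami and Vardy [GV]; see also [GGG].

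### Previous results

**Algorithms.** Guruswami and Sudan [GS] solve the problem in polynomial time, over every field, for $\tau<n-\sqrt{n(K-1)}$. In characteristic $p>K$, Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ] reach $\tau=(1-R-\varepsilon)n$ in time polynomial in the field size, for fixed $R,\varepsilon>0$. See also [Jer, HKS].

**Hardness.** Write $\tau=n-K-D$. The problem is NP-hard for $D=1$ [GV] and for $D\le c\log n/\log\log n$ [GGG]. Wan and Zhang [WZ] extended this to polynomially large but sublinear $D$. Cheng and Wan [CW1, CW2] reduce discrete logarithms to decoding full-length codes, again with $D=o(n)$. To my knowledge, no hardness result was known for $D=\Omega(n)$.

**List sizes.** Improving on [GR, BKR], Alrabiah, Goyal and Guruswami [AGG] construct lists of size $n^{\Omega(\log n)}$ just beyond the Johnson radius, at rates $q^{-2}$ and $(1-1/q)^2$. Zhu [Zhu] independently obtained such lists in characteristic two, as did Dao, Kominers, Thaler and Zheng (see [AGG]). These results show that a decoder cannot print all nearby codewords. They leave open whether it can find one.

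### New results

ETH asserts that 3-SAT requires exponential time in the number of variables, and rETH asserts this for bounded-error randomized algorithms. We use a standard consequence: under ETH, 3-colourability of $N$-vertex graphs of maximum degree 4 cannot be decided in time $2^{o(N)}$ [IPZ, CFG+]. Under rETH the same holds for randomized algorithms.

**Theorem 1.** Fix a prime power $q\ge3$ and $0<\gamma<1/2$, and put $R=(1-1/q)^2$. There is a randomized reduction, running in time $2^{O(\sqrt N)}$, with the following property. It maps an $N$-vertex graph $\Gamma$ of maximum degree 4 to a power $n$ of $q$, an integer $K\in[Rn-n^{1/2+\gamma},Rn]$ and a word $y$, such that:

- if $\Gamma$ is 3-colourable, then with probability $1-o(1)$,
$$\operatorname{dist}(y,\mathrm{RS}(n,K))\le(1-\sqrt R)n+n^{1/2+\gamma};$$
- otherwise, with probability 1,
$$\operatorname{dist}(y,\mathrm{RS}(n,K))>(1-\sqrt R+q^{-4})n.$$

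Hence, under rETH, the two cases cannot be distinguished in time $n^{o(\log n)}$.

At these rates the Guruswami–Sudan radius is therefore optimal up to $n^{1/2+\gamma}$ errors. This holds even for a decoder that outputs just one codeword and may exceed the promised distance by a small constant fraction of $n$. Taking $q=3$, the distance to a full-length Reed–Solomon code is hard to approximate within any constant factor below $28/27$.

**Theorem 2.** Fix a prime $p$ and a rational $R\in(0,1)$. There are constants $\rho_1<\rho_2<1-R$ for which the following holds under rETH. For Reed–Solomon codes of length $n$ and dimension $\lfloor Rn\rfloor$, over fields of characteristic $p$ and size at most $n^2$, no $n^{o(\log n)}$-time algorithm distinguishes distance at most $\rho_1n$ from distance greater than $\rho_2n$.

**Theorem 3.** Fix $0<\gamma<1/2$. Consider bounded distance decoding of $\mathrm{RS}(n,K)$ with $n$ a power of two, $K\in[n/4-n^{1/2+\gamma},n/4]$ and $\tau\le n/2+n^{1/2+\gamma}$. This problem has no polynomial-time algorithm unless $\mathrm{FPT}=\mathrm W[1]$. It has no $n^{o(\log n)}$-time algorithm unless ETH fails.

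These are quasi-polynomial lower bounds. We do not prove NP-hardness, and we reach the Johnson radius only at the rates $(1-1/q)^2$.

### Method and credit

Jin, Luo and Xing [JLX] build repair schemes by composing a linearized polynomial with a *good polynomial*, one that is constant on the blocks of a partition, such as a field norm. They then lower the degree by reducing modulo $X^n-X$. We apply this *degree descent* to error-locator polynomials.

The locators in Lemma 6 are a variant of the trace-of-norm family of [AGG], with subfield coefficients that let us locate the radical. The last identity in (2) also appears in [AGG]. Combining a dense cluster of codewords with a random linear map follows Dumer, Micciancio and Sudan [DMS].

The main new ingredient is a converse to the construction. Lemma 5 shows that, for suitable syndromes, *every* error pattern up to a constant beyond the Johnson radius is supported on a quadric. Shortening the code forces this quadric to avoid chosen points, and such constraints encode graph colouring.

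## 2. Setup and degree descent

Fix a power $q\ge2$ of a prime $p$, and a multiple $c$ of $4p$ with $1/(2c)\le\gamma$. For integers $1\le t\le\ell$, put
$$k=c\ell,\quad m=2k,\quad n=q^m,\quad F=\mathbb F_n,\quad E=\mathbb F_{q^\ell},$$
$$u=n/q,\quad \Delta=q^{k+t-1},\quad d=u+\Delta,\quad r=u+d-d/q,\quad K_0=n-r.$$
Then $\Delta\le n^{1/2+\gamma}/q$ and $2t\le m/8$, and
$$K_0=(1-1/q)^2n-(1-1/q)\Delta. \tag{1}$$
Throughout, $\ell$ is sufficiently large and implied constants may depend on $q$ and $\gamma$. Small input graphs can be padded with isolated vertices. We write $\operatorname{Tr}$ for the trace from $F$ to $\mathbb F_q$. Subspaces and dimensions are over $\mathbb F_q$.

For a word $e\in F^F$, define
$$S_e(X)=\sum_{\alpha\in F}\frac{e(\alpha)}{X-\alpha}
=\sum_{j\ge0}\Big(\sum_{\alpha}e(\alpha)\alpha^j\Big)X^{-j-1}.$$
The degree of a rational function is that of its numerator minus that of its denominator. The dual of $\mathrm{RS}(n,K_0)$ is $\mathrm{RS}(n,r)$, so $e\in\mathrm{RS}(n,K_0)$ exactly when $\deg S_e<-r$. Thus, for each $\kappa\in F^*$,
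$$\mathcal C_\kappa=\{e:\deg(S_e-X^{-u}-\kappa X^{-r})<-r\}$$
is a coset of $\mathrm{RS}(n,K_0)$.

A polynomial is *$\mathbb F_q$-valued* if it maps $F$ into $\mathbb F_q$. Let $\mathcal Q$ be the $\mathbb F_q$-space of $\mathbb F_q$-valued polynomials in the $F$-span of
$$X^{q^a+q^b},\qquad 0\le a<b<m,\quad k-t\le b-a\le k+t.$$
Each $\Theta\in\mathcal Q$ is a quadratic form on $F$ over $\mathbb F_q$. Its *polar form* is $B(x,y)=\Theta(x+y)-\Theta(x)-\Theta(y)$, and its *radical* is $\operatorname{Rad}\Theta=\{x:B(x,\cdot)=0\}$.

**Lemma 4 (degree descent).** Let $g$ be $\mathbb F_q$-valued of degree at most $d$. Write $g=X^us+h$ with $\deg h<u$.

(a) We have
$$g=Xs^q+h^q,\qquad g'=s^q,\qquad g^q-g=(X^n-X)g'. \tag{2}$$

(b) $g=g(0)+\operatorname{Tr}(g'(0)X)+\Theta$ for some $\Theta\in\mathcal Q$.

(c) If $\Theta\in\mathcal Q$ is nonzero, then $\Theta'$ is the $q^{k-t}$-th power of a nonzero $q$-linearized polynomial of degree at most $q^{2t}$. Its roots in $F$ form $\operatorname{Rad}\Theta$. In particular, $\dim\operatorname{Rad}\Theta\le2t$.

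*Proof.* (a) Modulo $X^n-X$, the polynomial $g^q=X^ns^q+h^q$ reduces to $Xs^q+h^q$. This has degree less than $n$ and agrees with $g$ on $F$, so it equals $g$. The other two identities follow.

(b) By (a), the set of exponents occurring in $g$ is closed under cyclic rotation of the $m$ base-$q$ digits. Each rotation raises the corresponding coefficient to the $q$-th power.

All exponents are at most $d=q^{m-1}+q^{m-1-(k-t)}$. So every digit is 0 or 1, and any two 1s are at cyclic distance at least $k-t>m/3$. An exponent therefore has at most two 1s.

The parts of $g$ with zero, one and two nonzero digits are separately $\mathbb F_q$-valued. The second part is $\operatorname{Tr}(g'(0)X)$, and the third lies in $\mathcal Q$.

(c) By rotation, $\Theta$ contains a monomial with $a=0$. So $\Theta'$ is a nonzero combination of the $X^{q^b}$ with $k-t\le b\le k+t$. For fixed $x\in F$, the polynomial $B(x,Y)$ is linearized and $\mathbb F_q$-valued, has degree less than $n$, and has $Y$-coefficient $\Theta'(x)$. Hence $B(x,y)=\operatorname{Tr}(\Theta'(x)y)$. ∎

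Call $g$ *split* if it is $\mathbb F_q$-valued, has degree $d$, and has $d$ distinct roots in $F$. For split $g$, define the word $e_g$ by $S_{e_g}=s/g$. At a root $\alpha$ of $g$ we have $e_g(\alpha)=s(\alpha)/g'(\alpha)$, so
$$e_g(\alpha)^q=g'(\alpha)^{1-q}\ne0. \tag{3}$$
Thus the support of $e_g$ is exactly the zero set of $g$, and $\operatorname{wt}(e_g)=d$.

Since $\deg(Xs^q)=q\Delta+1<d$, equation (2) gives $\deg h=d/q$. In the identity $s/g=X^{-u}-X^{-u}h/g$, the last term therefore has degree $-r$. Hence $e_g\in\mathcal C_\kappa$ for some $\kappa\ne0$.

## 3. Rigidity beyond the Johnson radius

**Lemma 5.** If $\kappa\in F^*$, $e\in\mathcal C_\kappa$ and $\operatorname{wt}(e)\le d+n/q^4$, then $e=e_g$ for a split polynomial $g$.

*Proof.* Write $S_e=\Omega/\Lambda$, where $\Lambda=\prod_{e(\alpha)\ne0}(X-\alpha)$. Then $\gcd(\Omega,\Lambda)=1$. Put $\deg\Lambda=d+z$, where $z\le n/q^4$ may a priori be negative.

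Since $\deg S_e=-u$, we have $\deg\Omega=\Delta+z$. Since $\kappa\ne0$, the polynomial
$$M=\Lambda-X^u\Omega=-\Lambda X^u(S_e-X^{-u})$$
has degree exactly $d+z+u-r=d/q+z$.

Apply degree descent to $\Lambda^q$, setting
$$W=X\Omega^q+M^q=\Lambda^q-(X^n-X)\Omega^q. \tag{4}$$
The first expression gives $\deg W=d+qz$ and $W'=\Omega^q$. By the second, a common root of $W$ and $\Omega$ would be a root of $\Lambda$. Hence $W$ is squarefree.

The second expression also shows that the roots of $W$ in $F$ are exactly those of $\Lambda$. So $W$ has exactly $(q-1)z$ roots outside $F$, and $z\ge0$. We show that $z=0$.

Let $p_j$ be the sum of the $j$-th powers of all roots of $W$. The rational function $W'/W=\sum_jp_jX^{-j-1}$ has degree $q\Delta-d$. Therefore
$$p_j=0\qquad\text{for }0\le j<d-q\Delta-1=(1-o(1))u.$$
For $0\le a<(q-1)z$, we have $q^2a+1\le(1-1/q)u$ and $a+n/q^2\le3u/4$. Both indices lie in this range, so
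$$0=(p_{a+n/q^2})^{q^2}-p_{q^2a+1}
=\sum_{W(\theta)=0}(\theta^{q^2})^a(\theta^n-\theta).$$
Roots in $F$ contribute zero. If $z>0$, the remaining terms form a square Vandermonde system with distinct nodes $\theta^{q^2}$. It forces $\theta^n=\theta$ for roots outside $F$, which is impossible.

Thus $z=0$, and $W=\psi\Lambda$ for some $\psi\in F^*$. By (4), $\Lambda(\alpha)^q=\psi\Lambda(\alpha)$ for every $\alpha\in F$. Let $\lambda$ be a nonzero value of $\Lambda$ on $F$. Then $\psi=\lambda^{q-1}$, so $g=\Lambda/\lambda$ is $\mathbb F_q$-valued and hence split.

Finally, $g=X^u\Omega/\lambda+M/\lambda$ with $\deg M<u$. So $s=\Omega/\lambda$ and $S_e=s/g$. ∎

## 4. Many split polynomials

Put $Q=q^k$. For a $t$-dimensional subspace $V\subseteq E$ and $\nu\in E^*$, define
$$G=\nu\prod_{v\in V}(X-v),\qquad
\Theta_G=\sum_{j=0}^{k-1}\big(G^{Q+1}\big)^{q^j}\bmod(X^n-X).$$
The polynomial $G$ is separable and $q$-linearized, with coefficients in $E$. Let $U\subseteq E$ be the orthogonal complement of $G(E)$ under the form $\operatorname{Tr}_{E/\mathbb F_q}(xy)$. Then $\dim U=t$.

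**Lemma 6.**

(a) $\Theta_G$ is a nonzero element of $\mathcal Q$.

(b) $\operatorname{Rad}\Theta_G=G^{-1}(U)$. This space has dimension $2t$, contains $V$, and lies in $\mathbb F_{q^{p\ell}}$. Each of its elements $x$ satisfies $x^{q^\ell}-x\in V$.

(c) If $x_0\in F$ and $\Theta_G(x_0)\ne0$, then $g=\Theta_G(X+x_0)-\Theta_G(x_0)$ is split. Moreover $g=\Theta_G+\operatorname{Tr}(\beta X)$ with $\beta=g'(0)\ne0$.

*Proof.* (a) As a function on $F$, $\Theta_G$ is a trace of a norm, so it is $\mathbb F_q$-valued. Before reduction, its exponents are $q^{a+j}+q^{k+b+j}$ with $0\le a,b\le t$. Reduction takes the indices modulo $m$, so $\Theta_G\in\mathcal Q$.

Its polar form is $\operatorname{Tr}(G(x)^QG(y))$. This is nonzero, because $\operatorname{Tr}(x^Qy)$ is nondegenerate and $\dim G(F)=m-t>m/2$.

(b) The preimage $G^{-1}(U)$ in the algebraic closure has $q^{2t}$ elements and contains $V$. Let $x$ belong to it, and put $v=x^{q^\ell}-x$. Then $G(v)=G(x)^{q^\ell}-G(x)=0$, so $v\in V$. Iterating gives $x^{q^{p\ell}}=x+pv=x$. In particular $x\in F$.

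Since $G(x)\in U\subseteq E$, every $y\in F$ satisfies
$$\operatorname{Tr}(G(x)^QG(y))
=\operatorname{Tr}_{E/\mathbb F_q}\big(G(x)\,G(\operatorname{Tr}_{F/E}y)\big)=0.$$
So $G^{-1}(U)\subseteq\operatorname{Rad}\Theta_G$. Lemma 4(c) gives equality.

(c) By (b) and Lemma 4(c), all roots of $\Theta_G'$ in the algebraic closure lie in the radical, and $\deg\Theta_G'=q^{k+t}=q\Delta$. By (2), $\deg\Theta_G=d$.

For $x$ in the radical, $G(x)\in E$, and so
$$\Theta_G(x)=c\operatorname{Tr}_{E/\mathbb F_q}(G(x)^2)=0.$$
Hence $g$ takes the nonzero value $-\Theta_G(x_0)$ at every root of $g'$. Thus $\gcd(g,g')=1$, and (2) implies $g\mid X^n-X$.

The formula for $g$ follows by polarization. Finally, $\beta\ne0$ because 0 is a simple root of $g$. ∎

## 5. Random restrictions

A large family of forms contains any prescribed form on a random small subspace. Write $\mathbf b_1,\mathbf b_2,\dots$ for standard basis vectors.

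**Lemma 7.** Let $1\le w\le m/20$ and $\beta\in F^*$, and let $\pi$ be a quadratic form on $\mathbb F_q^w$. Let $\mathcal F\subseteq\mathcal Q\setminus\{0\}$ have size at least $nq^{w^2}$. Choose a linear map $\phi:\mathbb F_q^w\to F$ uniformly, subject to $\operatorname{Tr}(\beta\phi(x))=x_1$ for all $x$. Then, with probability $1-o(1)$, some $\Theta\in\mathcal F$ satisfies $\Theta\circ\phi=\pi$.

*Proof.* Let $H=\{y:\operatorname{Tr}(\beta y)=0\}$. The vectors $y_j=\phi(\mathbf b_j)$ are independent, and each is uniform on a coset of $H$.

Let $\sigma\in\{1,2\}$, and let $\Theta_1,\dots,\Theta_\sigma\in\mathcal Q$ be linearly independent, with polar forms $B_a$. We claim that, uniformly in these choices,
$$\Pr[\Theta_a\circ\phi=\pi\text{ for all }a]=(1+o(1))q^{-\sigma w(w+1)/2}. \tag{5}$$

Let $\Theta$ be a nontrivial linear combination of the $\Theta_a$. By Lemma 4(c), its polar form $B$ has rank at least $7m/8$. Suppose $y$ is uniform on a coset of a subspace $A$ of codimension at most $2w$. Then $B$ has rank at least $m/2$ on both $A\times A$ and $A\times H$. This gives two estimates.

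1. The tuple $(\Theta_a(y))_a$ takes each value with probability $q^{-\sigma}\pm q^{-m/4}$. Indeed, for a nontrivial additive character $\chi$ of $\mathbb F_q$,
$$|\mathbb E\chi(\Theta(y))|^2\le\Pr_{v\in A}[B(v,A)=0]\le q^{-m/2},$$
and Fourier inversion applies.
2. The functional $B(y,\cdot)|_H$ takes each value with probability at most $q^{-m/2}$.

Let $\mathcal E_j$ be the event that every $\Theta_a\circ\phi$ agrees with $\pi$ on the span of $\mathbf b_1,\dots,\mathbf b_j$. Define
$$\delta_j=\sigma j-\dim\operatorname{span}\{B_a(y_i,\cdot)|_H:a\le\sigma,\ i\le j\}.$$
Then $\delta_j\le\delta_{j+1}\le\delta_j+2$.

Fix $y_1,\dots,y_j$ satisfying $\mathcal E_j$, where $j<w$. The event $\mathcal E_{j+1}$ imposes $\sigma j$ linear and $\sigma$ quadratic equations on $y_{j+1}$. The linear equations hold with probability at most $q^{-\sigma j+\delta_j}$, with equality if $\delta_j=0$.

Conditioned on the linear equations, $y_{j+1}$ is uniform on an affine space of codimension at most $2w$. By estimate 1, the quadratic equations hold with probability $q^{-\sigma}\pm q^{-m/4}$.

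The event $\delta_{j+1}>\delta_j$ requires a nontrivial combination of the new functionals to lie in the span of the old ones. By estimate 2, its conditional probability is at most $q^{2+2j-m/2}\le q^{2w-m/2}$.

Put $\Phi_j=\mathbb E[1_{\mathcal E_j}q^{(w-j)\delta_j}]$ and $\Psi_j=\Pr[\mathcal E_j,\ \delta_j=0]$. Since $q^{2w}q^{2w-m/2}\le q^{-m/4}$, we obtain
$$\Phi_{j+1}\le\Phi_j\,q^{-\sigma j}(q^{-\sigma}+2q^{-m/4}),\qquad
\Psi_{j+1}\ge\Psi_j\,q^{-\sigma j}(q^{-\sigma}-2q^{-m/4}).$$
Now $\Phi_0=\Psi_0=1$ and $\Psi_w\le\Pr[\mathcal E_w]=\Phi_w$. Multiplying over $j$ proves (5).

Let $Y$ count the forms $\Theta\in\mathcal F$ with $\Theta\circ\phi=\pi$. By (5) with $\sigma=1$, we have $\mathbb EY\to\infty$. Each form has only $q-1$ nonzero scalar multiples, so (5) with $\sigma=2$ gives
$$\mathbb EY^2\le(q-1)\mathbb EY+(1+o(1))(\mathbb EY)^2.$$
Chebyshev's inequality completes the proof. ∎

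## 6. Proof of Theorem 1

In this section $q\ge3$. We first encode $N$ vertices in a quadratic form with $O(\sqrt N)$ variables. The grouping step is in the spirit of [CFG+].

**Lemma 8.** From an $N$-vertex graph $\Gamma$ of maximum degree 4, one can compute in polynomial time an integer $w=\Theta(\sqrt N)$ and a set $Z\subseteq\mathbb F_q^w$ of size $O(N)$ with the following property. The graph $\Gamma$ is 3-colourable if and only if some quadratic form $\pi$ satisfies
$$x_1+\pi(x)\ne0\qquad\text{for all }x\in Z. \tag{6}$$

*Proof.* **Placing the vertices in a grid.** Colour $\Gamma$ greedily with five colours. Cut the colour classes into at most $\sqrt N+5$ independent sets, called *rows*, each of size at most $\lceil\sqrt N\rceil$.

Two distinct vertices *conflict* if one of them shares a row with the other or with a neighbour of the other. Each vertex has fewer than $L=9\lceil\sqrt N\rceil$ conflicts. Greedily assign one of $L$ *columns* to each vertex, so that conflicting vertices receive different columns.

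Each vertex $v$ now occupies its own cell $(i_v,j_v)$ of an $L\times L$ grid. If $vv'$ is an edge, then the cell $(i_{v'},j_v)$ is empty. Indeed, its occupant could not be $v$, since rows are independent, and any other occupant would conflict with $v$.

**Available constraints.** Condition (6) can express two kinds of constraint.

- If $x_1=0$, putting $x$ in $Z$ requires $\pi(x)\ne0$.
- If $x_1=1$ and $a\ne0$, putting $-x/a$ in $Z$ requires $\pi(x)\ne a$. So we can require $\pi(x)\in S$ for any set $S\subseteq\mathbb F_q$ containing 0.

**The encoding.** Take $w=2L+1$, and write $x=(x_1,\xi,\eta)$ with $\xi,\eta\in\mathbb F_q^L$. Require
$$\pi(1,\xi,0)=\pi(1,0,\eta)=0$$
for all $\xi,\eta$ of Hamming weight at most two. A polynomial of degree at most $2<q$ that vanishes on $\mathbb F_q^2$ is zero. These constraints therefore say exactly that $\pi(x)=\xi^{\mathsf T}A\eta$ for some matrix $A$.

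Fix a three-element set $S\subseteq\mathbb F_q$ containing 0. Using the points $(1,\mathbf b_i,\mathbf b_j)$, require $A_{ij}\in S$ on occupied cells and $A_{ij}=0$ on empty cells. For each edge $vv'$, require
$$\pi(0,\ \mathbf b_{i_v}+\mathbf b_{i_{v'}},\ \mathbf b_{j_v}-\mathbf b_{j_{v'}})\ne0.$$
The two cross cells are empty, so this says $A_{i_vj_v}\ne A_{i_{v'}j_{v'}}$.

The solutions are thus exactly the proper colourings with colour set $S$. We used $O(L^2)=O(N)$ points. ∎

### The reduction

Apply Lemma 8, and set $t=2w$ and $\ell=12w$. Then $w\le m/20$ and $n=2^{\Theta(\sqrt N)}$.

For each $t$-dimensional subspace $V\subseteq E$, apply Lemma 6 with $\nu=1$ and the first admissible $x_0$ in a fixed ordering of $F$. This gives a split polynomial
$$g_V=\Theta_V+\operatorname{Tr}(\beta_VX),\qquad e_{g_V}\in\mathcal C_{\kappa_V}.$$
Call $(\kappa_V,\beta_V)$ the *label* of $V$. The reduction proceeds as follows.

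1. Choose one $V$ uniformly. Compute its label $(\kappa,\beta)$ and the word $y_0=e_{g_V}$. Note that $y_0(0)\ne0$.
2. Choose $\phi$ as in Lemma 7. If $0\in\phi(Z)$, output $K=K_0$ and the evaluation of $X^{K_0}$, and stop. This word has distance at least $r>u+n/q^4$ from the code.
3. Put $T=\phi(Z)\cup\{0\}$ and $\Pi=\prod_{\alpha\in T}(X-\alpha)$. Let $I$ be the polynomial of degree less than $|T|$ with $I(0)=0$ and $I=y_0$ on $\phi(Z)$.
4. Output $K=K_0-|T|$ and the word $y$ equal to $(y_0-I)/\Pi$ outside $T$ and to 0 on $T$.

This takes time $n^{O(1)}$. Since $|T|=O(\log^2n)$, equation (1) puts $K$ in the required range.

The map $f\mapsto e=y_0-I-\Pi f$ is a bijection from the polynomials of degree less than $K$ onto
$$\{e\in\mathcal C_\kappa:\ e(0)=y_0(0),\ \ e|_{\phi(Z)}=0\}. \tag{7}$$
Outside $T$ we have $e=\Pi\cdot(y-f)$. Hence
$$\operatorname{wt}(e)-1\le\operatorname{dist}(y,f)\le\operatorname{wt}(e)+|T|. \tag{8}$$

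### Completeness

There are at least $q^{t(\ell-t)}=q^{20w^2}$ subspaces and at most $n^2$ labels. With probability at least $1-1/n$, the sampled label is shared by at least $n^{-3}q^{20w^2}$ subspaces.

Let $\mathcal F$ be the set of forms arising from these subspaces. Each form arises from at most $q^{2t^2}=q^{8w^2}$ subspaces, because they all lie in its $2t$-dimensional radical. Since $n=q^{O(w)}$,
$$|\mathcal F|\ge n^{-3}q^{12w^2}\ge nq^{w^2}.$$

Suppose $\Gamma$ is 3-colourable, and fix $\pi$ satisfying (6). By Lemma 7, with probability $1-o(1)$ some $\Theta\in\mathcal F$ has $\Theta\circ\phi=\pi$. The polynomial $g=\Theta+\operatorname{Tr}(\beta X)$ is then split, with $e_g\in\mathcal C_\kappa$, and
$$g(\phi(x))=x_1+\pi(x)\ne0\qquad(x\in Z).$$
In particular $0\notin\phi(Z)$, and $e_g$ vanishes on $\phi(Z)$. By (3), $e_g(0)^q=\beta^{1-q}=y_0(0)^q$.

So $e_g$ belongs to the set (7). By (8), the distance from $y$ to the code is at most $d+|T|\le u+n^{1/2+\gamma}$.

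### Soundness

Suppose the output is within distance $u+n/q^4$ of the code. Then the reduction did not stop at step 2. By (8), some $e$ in the set (7) has weight at most $d+n/q^4$. By Lemma 5, $e=e_g$ for a split $g$.

Since $e(0)=y_0(0)\ne0$, we have $g(0)=0$, and (3) gives $g'(0)\in\mathbb F_q^*\beta$. Rescale $g$ by an element of $\mathbb F_q^*$ so that $g'(0)=\beta$. Lemma 4(b) then gives $g=\operatorname{Tr}(\beta X)+\Theta$ with $\Theta\in\mathcal Q$.

As $e$ vanishes on $\phi(Z)$, the polynomial $g$ has no zero there. Thus $\pi=\Theta\circ\phi$ satisfies (6), and $\Gamma$ is 3-colourable.

Finally, $u=(1-\sqrt R)n$ and $n^{o(\log n)}=2^{o(N)}$. This proves Theorem 1. ∎

## 7. Proof of Theorem 2

Choose a power $q\ge3$ of $p$ such that $a=1-1/q$ satisfies $a^2>R$. Put $\varepsilon=q^{-4}/3$, so that $a^2\le a-3\varepsilon$.

Take an instance $(n,K,y)$ from Theorem 1 for this $q$. Let $n'=\lceil K/R\rceil$. Then $K=\lfloor Rn'\rfloor$ and $n<n'=O(n)$. Pass to the field $\mathbb F_{n^2}$, add $n'-n$ new evaluation points, and extend $y$ by independent uniform symbols.

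In the near case, some codeword still has at least $(a-\varepsilon)n$ agreements.

In the far case, every codeword has fewer than $(a-3\varepsilon)n$ agreements on the old points. This is clear if it has fewer than $K\le a^2n$ such agreements. Otherwise interpolation shows that its coefficients lie in $F$, and Theorem 1 applies.

Now fix a set of $\lceil(a-2\varepsilon)n\rceil$ positions, fewer than $(a-3\varepsilon)n$ of them old. List the old positions first. A codeword agreeing with $y$ on this set is determined by the first $K$ positions. The last $\lfloor\varepsilon n\rfloor$ positions are new and are not among those $K$. They all match with probability $n^{-2\lfloor\varepsilon n\rfloor}$.

A union bound over at most $2^{n'}$ sets shows that, with probability $1-o(1)$, every codeword in the far case has fewer than $(a-2\varepsilon)n$ agreements.

Since $n/n'\to\lambda=R/a^2$, we may take any constants with
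$$1-\lambda(a-\varepsilon)<\rho_1<\rho_2<1-\lambda(a-2\varepsilon).$$
The last quantity is less than $1-R$. ∎

## 8. Proof of Theorem 3

Here $q=2$. We give a deterministic reduction from $t$-Clique, where $t\ge2$, on a graph with $N$ vertices. It produces at most $n^4$ words, where $n=2^{O(t)}N^{O(1)}$. The graph has a $t$-clique if and only if one of these words is close to the code.

### Cliques as subspaces

Identify the vertices with distinct elements of $\mathbb F_{2^b}$, where $b=\lceil\log_2N\rceil$. Put $\hat v=(v,v^3)$, as in a BCH parity-check matrix. For $v\ne v'$, the sum $\hat v+\hat v'$ is nonzero and determines $v+v'$ and $vv'$. It therefore determines $\{v,v'\}$.

Let $Y\subseteq\mathbb F_2^t\times\mathbb F_{2^b}^2$ consist of:

- the zero vector;
- $(\mathbf b_i,\hat v)$ for every $i$ and every vertex $v$;
- $(\mathbf b_i+\mathbf b_j,\hat v+\hat v')$ for all $i\ne j$ and every edge $vv'$;
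- every vector whose first component has Hamming weight at least three.

A $t$-dimensional subspace contained in $Y$ projects bijectively onto $\mathbb F_2^t$. It is therefore spanned by vectors $(\mathbf b_i,\hat v_i)$, and their pairwise sums force the $v_i$ to form a clique. Conversely, a clique gives such a subspace. So $Y$ contains a $t$-dimensional subspace exactly when the graph has a $t$-clique.

### The reduction

Set $\ell=t+2b+2$, and identify the ambient space of $Y$ with a subspace of $E$ of codimension two. Let $a_1,a_2,a_3$ be the nonzero elements of a complement. Put
$$E_2=\mathbb F_{2^{2\ell}},\qquad \mu(x)=x^{2^\ell}+x,\qquad
Z=Y\cup\{x\in E_2:\mu(x)\in Y\setminus\{0\}\}.$$
Then $Z\cap E=Y$, so no $a_j$ lies in $Z$.

Consider every $(\kappa,\beta,\beta_1,\beta_2)\in(F^*)^4$ for which $\beta_3=\beta+\beta_1+\beta_2$ is nonzero. Let $\omega$ be the word equal to $\beta^{-1/2}$ on $Z$, to $\beta_j^{-1/2}$ at $a_j$, and to zero elsewhere. Find some $y_\kappa\in\mathcal C_\kappa$ by linear algebra, and output
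$$y=y_\kappa-\omega,\qquad K=K_0,\qquad \tau=d-2^{2t}-3.$$
These parameters lie in the stated ranges. The distance from $y$ to the code is $\min_{e\in\mathcal C_\kappa}\operatorname{wt}(e-\omega)$.

### Soundness

Suppose $e\in\mathcal C_\kappa$ and $\operatorname{wt}(e-\omega)\le\tau$. Then $\operatorname{wt}(e)\le d+|E_2|\le d+n/16$, so $e=e_g$ for a split $g$ by Lemma 5.

Since $e$ has weight $d$, it must agree with $\omega$ at $2^{2t}+3$ or more points of the support of $\omega$. By (3), agreement at $\alpha\in Z$ implies $g'(\alpha)=\beta$, and agreement at $a_j$ implies $g'(a_j)=\beta_j$.

The quadratic part of $g$ is nonzero, because $\deg g>u$. By Lemma 4, $g'$ is an affine map whose fibres have size at most $2^{2t}$. So there is agreement at all three $a_j$, and the fibre of $g'$ over $\beta$ has exactly $2^{2t}$ points, all in $Z$.

Since $a_1+a_2+a_3=0$, we get $g'(0)=\beta_1+\beta_2+\beta_3=\beta$. The fibre is therefore a $2t$-dimensional linear subspace contained in $Z$. The kernel and the image of $\mu$ on this subspace both lie in $Y$, and one of them has dimension at least $t$. Hence the graph has a $t$-clique.

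### Completeness

Let $V\subseteq Y$ be a subspace of dimension $t$. We first choose $\nu$ in Lemma 6 so that $G(E)\cap U=0$. Equivalently, the trace form must be nondegenerate on $G(E)$.

Let $z_1,\dots,z_{\ell-t}$ be a basis of the image of $E$ under $\prod_{v\in V}(X-v)$, and put $\lambda=\nu^2$. By Cauchy–Binet, the relevant Gram determinant is
$$\det\big(\operatorname{Tr}_{E/\mathbb F_2}(\lambda z_iz_{i'})\big)
=\sum_{\substack{J\subseteq\{0,\dots,\ell-1\}\\|J|=\ell-t}}
\Big(\det\big(z_i^{2^j}\big)_{i,\ j\in J}\Big)^2\,\lambda^{\sum_{j\in J}2^j}.$$
The exponents of $\lambda$ are distinct, positive and less than $2^\ell$. The coefficient for $J=\{0,\dots,\ell-t-1\}$ is the square of a nonzero Moore determinant. So the Gram determinant is nonzero for some $\lambda\in E^*$, which fixes $\nu$.

For this choice, Lemma 6(b) gives $\operatorname{Rad}\Theta_G\cap E=V$. It also shows that the radical lies in $E_2$ and is mapped into $V$ by $\mu$. Hence $\operatorname{Rad}\Theta_G\subseteq Z$.

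The form $\Theta_G$ vanishes on $E_2$, because $G(E_2)\subseteq E_2$ and $[\mathbb F_Q:E_2]=c/2$ is even. On the orthogonal complement of $E_2$ under its polar form, that form has rank at least $m-2t-4\ell>0$. We can therefore choose $x_0$ in this complement with $\Theta_G(x_0)=1$. The split polynomial $g$ of Lemma 6(c) then vanishes on all of $E_2$.

Take $\kappa$ with $e_g\in\mathcal C_\kappa$, and set $\beta=g'(0)$ and $\beta_j=g'(a_j)$. These values are nonzero because the roots of $g$ are simple. They satisfy $\beta_3=\beta+\beta_1+\beta_2$ because $g'$ is affine.

The support of the corresponding $\omega$ lies inside that of $e_g$. By (3), the two words agree on $\operatorname{Rad}\Theta_G\cup\{a_1,a_2,a_3\}$. Thus $\operatorname{wt}(e_g-\omega)\le\tau$.

### The lower bounds

A polynomial-time decoder would solve $t$-Clique in time $2^{O(t)}N^{O(1)}$, which gives $\mathrm{FPT}=\mathrm W[1]$.

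For the ETH bound, split an $N_0$-vertex instance of 3-colouring into $t=\lceil\sqrt{N_0}\rceil$ groups of size at most $t$. Form a graph whose vertices are the proper colourings of the individual groups, joining compatible colourings of different groups. It has at most $t3^t$ vertices, and its $t$-cliques correspond to the proper 3-colourings. Then $n=2^{O(\sqrt{N_0})}$, so an $n^{o(\log n)}$-time decoder would decide 3-colourability in time $2^{o(N_0)}$. ∎
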